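\documentclass[12pt]{amsart}
\usepackage{geometry,amssymb}
\usepackage{hyperref}

\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\QI}{\operatorname{QI}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\C}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\W}{\mathcal W}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\RR}{\mathcal R}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\EL}{\mathcal{EL}}
\newcommand{\PML}{\mathcal{PML}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prob}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Quasi-isometric rigidity of geometric graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

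\begin{document}

\begin{abstract}
We prove a large-scale form of the Ivanov Metaconjecture for all but finitely many surfaces of finite type. Let $X$ be any connected graph of curves and arcs on which the extended mapping class group acts with finitely many orbits of vertices and edges. Then every quasi-isometry of $X$ is at bounded distance from a mapping class. Two such graphs are quasi-isometric exactly when they come from the same surface and have the same witnesses. The results apply, for instance, to the arc graph, the separating curve graph, the Hatcher--Thurston graph and all multicurve graphs. The proof combines the dimension theory of the space of ending laminations with a study of algebraic closure in an ultrapower.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper determines the quasi-isometries between the graphs that are built from curves and arcs on a surface. It has two themes:
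\begin{enumerate}
\item \textbf{Rigidity}: the large-scale geometry of any one of these graphs recovers the mapping class group, together with its action.
\item \textbf{Classification}: the quasi-isometry type of such a graph amounts to a finite list of topological types of subsurfaces.
\end{enumerate}

\subsection{Motivation: geometric graphs, quasi-isometries, and the Ivanov Metaconjecture}

Let $\Sigma$ be a connected orientable surface of genus $g$ with $b$ punctures. Ivanov proved that automorphisms of the curve graph $\C(\Sigma)$ come from the extended mapping class group $\Mod^\pm(\Sigma)$ \cite{Iva97}. He later proposed that the same should hold for all sufficiently rich objects attached to $\Sigma$, by reduction to that theorem \cite{Iva06}. Brendle and Margalit confirmed this for a large class of complexes of regions \cite{BM}. Disarlo, Koberda and de la Nuez Gonz\'alez \cite{DKN} isolated the class of \emph{geometric graphs}, which contains the classical examples, and studied them all at once through augmented Cayley graphs of the mapping class group.

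A geometric graph usually involves arbitrary choices, such as how many intersections to allow along an edge. These choices change the graph but not its quasi-isometry type. It is therefore natural to ask for a form of the Metaconjecture that does not depend on them.

\begin{prob}\label{p:main}
Is every quasi-isometry of a connected geometric graph close to a mapping class? When are two connected geometric graphs quasi-isometric?
\end{prob}

The first question has been answered for a few graphs, one at a time. The answer is positive for the marking graph by Behrstock--Kleiner--Minsky--Mosher \cite{BKMM} (see also Hamenst\"adt \cite{Ham}), for the curve graph by Rafi--Schleimer \cite{RS}, and for the pants graph of all but finitely many surfaces by Bowditch \cite{Bow}. For the arc graph of $\Sigma_{g,1}$, see Aougab--Loving \cite[Theorem 1.3]{AL}.

On the second question, Kopreski \cite{Kop}, building on Vokes \cite{Vok}, classified these graphs up to \emph{equivariant} quasi-isometry. Aramayona--Parlier--Webb \cite{APW} showed that many of them are not quasi-isometric to curve graphs. Kuno--Kuramochi--Sakai \cite[Section 6]{KKS} ask whether two different multicurve graphs of the same rank can be quasi-isometric.

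\subsection{The main results of the paper}

For us, a \textbf{geometric graph} on $\Sigma$ is a nonempty graph on which $\Mod^\pm(\Sigma)$ acts with finitely many orbits of vertices and of edges, and whose vertices are labelled by nonempty finite sets of curves and arcs, in an equivariant and finite-to-one way. A \textbf{witness} is a connected essential subsurface, other than a pair of pants, off which no vertex can be isotoped. If two connected geometric graphs $X,X'$ have the same witnesses, then there is a coarsely equivariant quasi-isometry $\iota\colon X\to X'$, unique up to bounded distance; see \cite{Kop} or Lemma~\ref{l:model}.

\subsubsection{A large-scale form of the Metaconjecture}

\begin{theorem}\label{t:main}
Suppose that $g+b\geq 37$. Let $X$ and $X'$ be connected geometric graphs on $\Sigma$, and let $\phi\colon X\to X'$ be a quasi-isometry. Then $X$ and $X'$ have the same witnesses, and there is a unique $f\in\Mod^\pm(\Sigma)$ such that $\phi$ is at bounded distance from $f\circ\iota$. For fixed $X$, $X'$ and $\iota$, the bound depends only on the quasi-isometry constants of $\phi$.
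\end{theorem}

Thus, at the large scale, ``sufficiently rich'' can be taken to mean ``connected''.

\begin{corollary}\label{c:group}
If $g+b\geq37$, then the natural map $\Mod^\pm(\Sigma)\to\QI(X)$ is an isomorphism for every connected geometric graph $X$ on $\Sigma$. This applies to each of the following, whenever it is nonempty and connected:
\begin{enumerate}
\item the arc graph and the multiarc graphs;
\item the separating curve graph and the Torelli graph;
\item the nonseparating curve graph and the Schmutz Schaller graphs;
\item the Hatcher--Thurston graph;
\item the multicurve graphs.
\end{enumerate}
\end{corollary}

Definitions of these graphs are collected in \cite{DKN}.

\subsubsection{Classification up to quasi-isometry}

\begin{corollary}\label{c:class}
Let $X$ and $X'$ be connected geometric graphs on surfaces $\Sigma$ and $\Sigma'$, both satisfying $g+b\geq 37$. Then $X$ and $X'$ are quasi-isometric if and only if some homeomorphism $\Sigma\to\Sigma'$ carries the witnesses of $X$ onto those of $X'$.
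\end{corollary}

For these surfaces, this answers the question of Kuno--Kuramochi--Sakai.

\begin{corollary}\label{c:multi}
If $g+b\geq37$, then the $k$--multicurve graphs of $\Sigma$, for $1\leq k\leq 3g-3+b$, are pairwise not quasi-isometric.
\end{corollary}

\begin{remark}
The number $37$ comes from a dimension count and is not claimed to be sharp. Some restriction is needed, because the Farey graph is quasi-isometric to a tree. We do not treat the remaining finitely many surfaces. Nor do we treat graphs that are invariant only under a finite index subgroup, which the definition in \cite{DKN} also allows.
\end{remark}

\subsection{Some ideas in the proofs}

As Ivanov predicted for automorphisms, the proof is a reduction to the curve graph. We show that $\phi$ induces a quasi-isometry of $\C(\Sigma)$, and then we apply \cite{RS}.

The first step allows us to add witnesses. Rafi and Schleimer lift quasi-isometries of $\C(\Sigma)$ to the marking graph, using the fact that bounded sets do not separate $\C(\Sigma)$ at infinity; Russell generalized their argument in the appendix to \cite{GHPS}. In other hyperbolic geometric graphs, the sets that one must avoid are unbounded. We prove that no quasiconvex set of small enough dimension can separate, and this gives a lifting theorem for all of them. The input is Gabai's work on ending laminations \cite{Gab}. Dimension at infinity was used to tell such graphs apart in \cite{APW}.

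The second step removes witnesses. For this we iterate a theorem of Behrstock--Hagen--Sisto \cite{BHS21}, as is done in \cite{GHPS}. By removing witnesses, adding them, and removing them again, we reach a hyperbolic graph with a witness that fills about two thirds of $\Sigma$. In that graph, a quasi-isometry induces an exact isomorphism between two posets of subsurfaces.

We do not know which subsurfaces make up these posets, so we cannot analyze them by hand. The third step uses model theory instead. In an ultrapower, one can twist part of such a poset and leave the rest fixed. This reflects the building-like structure of saturated models found in \cite{DKN}, although we need none of the theorems of that paper. These partial twists control algebraic closure, and algebraic closure in turn controls subsurface projections.

\subsection{Guide to the paper}

Section~\ref{s:background} recalls the background, and Section~\ref{s:framework} introduces the augmented Cayley graphs and the notion of a thin set. Section~\ref{s:sep} proves that thin sets do not separate, and Section~\ref{s:lift} deduces the Lifting Theorem. Section~\ref{s:poset} constructs the poset, and Section~\ref{s:acl} studies its algebraic closure. The main results are proved in Section~\ref{s:proof}.

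\section{Background}\label{s:background}

In this section we fix notation and state the known facts that we use. Throughout, $g+b\geq 37$, and we write
\[\xi=3g-3+b,\qquad G=\Mod^\pm(\Sigma).\]
A bound is \textbf{uniform} if it depends only on $\Sigma$ and on choices made once and for all. A $K$--quasi-isometry has all of its constants at most $K$, so it sends adjacent vertices to points at distance at most $2K$.

\subsection{Domains and subsurface projections}

A \textbf{domain} is an isotopy class of connected essential subsurfaces other than a pair of pants. Annuli about curves are domains, and so is $\Sigma$. We write $\partial Y$ for the boundary multicurve of $Y$, which is the core if $Y$ is an annulus. We write $U\subseteq Y$ if $U$ can be isotoped into $Y$. As in \cite{DKN}, a domain therefore contains the annuli about its boundary curves. Distinct domains with disjoint representatives are \textbf{orthogonal}.

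A multicurve \textbf{cuts} $U$ if its projection $\pi_U$ to the curve graph $\C(U)$ is nonempty. If $\partial Y$ does not cut $U$, then $U$ is contained in $Y$ or orthogonal to $Y$. The group of orientation-preserving mapping classes supported in $Y$ is denoted $G[Y]$.

Fix a finite set $\RR$ of representatives for the $G$--orbits of domains. Fix a finite generating set of $G$ that includes generators of $G[D]$ for each $D\in\RR$, and write $|x|$ for word length. Fix a pseudo-Anosov element $t$ and a complete marking $\mu$. For $x\in G$, set $\pi_U(x)=\pi_U(x\mu)$. We write $d_U(\cdot,\cdot)$ for the diameter of the union of two projections. The \textbf{region} of a domain $Y\neq\Sigma$ is
\[Q_Y=\{x\in G\mid x^{-1}Y\in\RR\}.\]
It is an orbit of the stabilizer of $Y$, and $xQ_Y=Q_{xY}$. The following facts are standard \cite{MM,BKMM}.

\begin{enumerate}
\item[(P1)] Disjoint multicurves that cut $U$ have uniformly close projections, and $\pi_U$ is uniformly coarsely Lipschitz for the word metric.
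\item[(P2)] For a multicurve $m$, the supremum of $d_U(m,1)$ over the domains $U$ cut by $m$ is finite. Only finitely many multicurves have this supremum below a given number.
\item[(P3)] (Bounded geodesic image.) There is a uniform $C$ such that if multicurves or markings $\alpha,\beta$ cut $U\neq\Sigma$ and $d_U(\alpha,\beta)>C$, then $d_\Sigma(\alpha,\partial U)\leq d_\Sigma(\alpha,\beta)+C$.
\item[(P4)] If $x\in Q_Y$ and $\partial Y$ cuts $U$, then $d_U(x,\partial Y)$ is uniformly bounded. For every $x\in G$ there is an $x'\in Q_Y$ such that $d_U(x,x')$ is uniformly bounded for all $U$ not cut by $\partial Y$.
\item[(P5)] Let $x\in Q_D$. If $U\not\subseteq D$, then $\pi_U(G[D]x)$ has uniformly bounded diameter. If $U\subseteq D$, then $G[D]x$ comes within uniformly bounded word distance of $Q_U$.
\item[(P6)] Each vertex of $\C(Y)$ is moved a uniformly bounded distance by some loxodromic element of $G[Y]$. The group $G[Y]$ fixes every domain whose boundary does not cut $Y$.
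\end{enumerate}

We will reduce Theorem~\ref{t:main} to the following result. It incorporates the theorem of Ivanov, Korkmaz and Luo on automorphisms of $\C(\Sigma)$.

\begin{theorem}[Rafi--Schleimer \cite{RS}]\label{t:RS}
Every quasi-isometry of $\C(\Sigma)$ is at bounded distance from a unique element of $G$.
\end{theorem}

\subsection{Ending laminations}

The Gromov boundary of $\C(\Sigma)$ is the space $\EL$ of ending laminations \cite{Kla}, which is therefore completely metrizable. The space $\PML$ of projective measured laminations is a PL sphere of dimension $2\xi-1$. In a train track chart, the measures supported on a given $\lambda\in\EL$ form a compact convex cell of dimension at most $\xi-1$ \cite{Pap}.

Fix a hyperbolic metric. For compactly supported laminations $\nu,\nu'$, let $\delta(\nu,\nu')$ be the least distance, in the projective tangent bundle, between a line tangent to $\nu$ and a line tangent to $\nu'$.

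For $\lambda\in\EL$ and a sequence $\nu_j$ in $\PML$ or $\EL$, write $\nu_j\to\lambda$ if every Hausdorff limit of a subsequence of the supports contains $\lambda$. In $\EL$ this is ordinary convergence. In $\PML$ it says that every accumulation point is supported on $\lambda$; see \cite[Section 1]{Gab}. In a compactly supported lamination containing $\lambda$, the closure of every leaf contains $\lambda$. Consequently,
\begin{equation}\label{e:tangent}
\nu_j\to\lambda\ \text{ and }\ \delta(\nu_j,\nu_j')\to0\quad\Longrightarrow\quad \nu'_j\to\lambda.
\end{equation}

\begin{theorem}[Gabai \cite{Gab}]\label{t:gabai}
Write $I=[0,1]$.
\begin{enumerate}
\item The space $\EL$ is $(\xi-2)$--connected, locally $(\xi-2)$--connected, and finite dimensional.
\item Let $k\leq\xi-1$ and $\epsilon>0$. For every continuous $v\colon I^k\to\EL$, there is a generic PL map $h\colon I^k\to\PML$ with $\delta(v(s),h(s))<\epsilon$ for all $s$. Conversely, for every generic PL map $h$ there is a continuous $v$ with this property.
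\end{enumerate}
\end{theorem}

Part (2) consists of the approximation lemmas of \cite[Section 13]{Gab}. Genericity means transversality to a certain countable family of cells. We need only that generic PL maps are dense.

\subsection{Dimension theory}

A map is \textbf{light} if its fibers are totally disconnected. We use the following classical facts about compact metric spaces \cite{HW}.
\begin{enumerate}
\item[(D1)] A space that admits maps with arbitrarily small fibers to polyhedra of dimension at most $n$ has dimension at most $n$.
\item[(D2)] A light map does not lower dimension.
\item[(D3)] A closed subset of $I^m$ of dimension at most $m-2$ has dense and connected complement. In particular, two such subsets do not cover $I^m$.
\end{enumerate}

\subsection{Model theory}

An element of a structure is \textbf{algebraic} over a set $E$, or lies in $\acl(E)$, if it satisfies a formula with parameters in $E$ that has finitely many solutions. It is \textbf{definable} over $E$ if it is the only solution of such a formula. An element of $\acl(E)$ has finite orbit under the automorphisms that fix $E$ pointwise. Elementary maps preserve both algebraicity and its failure.

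Fix a nonprincipal ultrafilter on $\mathbb N$. The ultrapower $\Omega^*$ of a countable poset $\Omega$ is an $\aleph_1$--saturated elementary extension of $\Omega$ \cite{TZ}. Hence, if $E\subseteq F\subseteq\Omega$ are finite and $a\in F\setminus\acl(E)$, then there is an elementary map $F\to\Omega^*$ that fixes $E$ pointwise and sends $a$ outside $\Omega$.

\section{Framework}\label{s:framework}

Here we replace geometric graphs by a finite list of models, and we introduce the notion of dimension used in the rest of the paper.

\subsection{Witness families and augmented Cayley graphs}

\begin{definition}[Witness family]
A \textbf{witness family} is a $G$--invariant set $\W$ of domains that contains $\Sigma$ and is upward closed under $\subseteq$. Its \textbf{rank} is the largest size of a pairwise orthogonal subset.
\end{definition}

\begin{definition}[The graph $\M(\W)$]
The graph $\M(\W)$ is the Cayley graph of $G$, with an extra edge from $x$ to $hx$ whenever $D\notin\W$, $x\in Q_D$ and $h\in G[D]$. We write $d_\W$ for its metric, which is left invariant.
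\end{definition}

This is the augmented Cayley graph of \cite{DKN} for the domains outside $\W$, viewed as a metric space. Up to quasi-isometry it is a factored space of $G$. It is therefore hierarchically hyperbolic, and its unbounded coordinate spaces are the $\C(U)$ with $U\in\W$ \cite[Proposition 2.4]{BHS17}. We need the following consequences. Two quantities \textbf{bound each other} if each is at most a uniform increasing function of the other.

\begin{theorem}[See \cite{BHS19,BHS21}]\label{t:hhs}
Let $\W$ be a witness family.
\begin{enumerate}
\item The quantities $d_\W(x,y)$ and $\sup_{U\in\W}d_U(x,y)$ bound each other. The map $\pi_\Sigma\colon\M(\{\Sigma\})\to\C(\Sigma)$ is a quasi-isometry.
\item Let $c_U\in\C(U)$ for $U\in\W$. Suppose that any two of the $c_U$ are within $r$ of the corresponding projections of a single element of $G$. Then all of them are within $r'=r'(r)$ of the projections of a single element of $G$.
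\item Any two points of $\M(\W)$ are joined by a uniform quasigeodesic that projects to a uniform unparametrized quasigeodesic in each $\C(U)$, $U\in\W$.
\item If $\W$ has rank one, then $\M(\W)$ is hyperbolic.
\end{enumerate}
\end{theorem}

Part (2) is the realization theorem. Its hypothesis implies the consistency inequalities, since each of them involves only two domains.

\begin{lemma}\label{l:model}
Let $X$ be a connected geometric graph with set of witnesses $\W$. Then $\W$ is a witness family, and each orbit map $\M(\W)\to X$ is a quasi-isometry.
\end{lemma}

\begin{proof}
The first claim is clear. By the \v Svarc--Milnor argument, an orbit map is a quasi-isometry from the Cayley graph of $G$ with respect to a finite set together with the stabilizers of finitely many representative vertices. By the Alexander method \cite{FM}, the stabilizer of a vertex $v$ is virtually the product of the groups $G[D]$, where $D$ runs over the finitely many maximal domains that $v$ misses. Conversely, $G[D]$ fixes a vertex if $D\notin\W$. So each of the two generating sets has bounded length with respect to the other.
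\end{proof}

Theorem~\ref{t:main} is thus a consequence of the following statement.

\begin{theorem}\label{t:body}
Let $\phi\colon\M(\W)\to\M(\W')$ be a $K$--quasi-isometry. Then $\W=\W'$, and there is a unique $f\in G$ such that $d_\W(\phi(x),fx)$ is bounded. The bound depends only on $K$ and $\Sigma$.
\end{theorem}

\subsection{Families of rank one}

Let $\HH$ be a witness family of rank one. It contains no annulus, since it would then also contain a complementary component of that annulus. If $Y\notin\HH$, then at most one component of $\Sigma\setminus Y$ lies in $\HH$. We call this component $A(Y)$ when it exists.

Any two members of $\HH$ fill a connected subsurface. So if $A_1,A_2\in\HH$ contain a common member of $\HH$, then they contain a largest one, which we call $A_1\wedge A_2$.

\begin{lemma}\label{l:regions}
The following hold in $\M(\HH)$.
\begin{enumerate}
\item For $Y\neq\Sigma$, the distance from $x$ to $Q_Y$ and the supremum of $d_U(x,\partial Y)$ over the $U\in\HH$ cut by $\partial Y$ bound each other. The regions are uniformly quasiconvex.
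\item There is a uniform $r_0$ such that if $Y\notin\HH$, if $d_\HH(x,Q_Y)>r_0$, and if $y$ is equal or adjacent to $x$, then $d_Y(x,y)\leq r_0$.
\item Let $Y\notin\HH$. If $A(Y)$ exists, then $Q_Y$ and $Q_{A(Y)}$ are at uniformly bounded Hausdorff distance. Otherwise $Q_Y$ is bounded.
\item Let $A,B\in\HH\setminus\{\Sigma\}$. Then $Q_A$ is unbounded, and it lies in a finite neighborhood of $Q_B$ if and only if $A\subseteq B$.
\item Let $A_1,A_2\in\HH\setminus\{\Sigma\}$. For large $r$, the intersection of the $r$--neighborhoods of $Q_{A_1}$ and $Q_{A_2}$ is at finite Hausdorff distance from $Q_{A_1\wedge A_2}$ if $A_1\wedge A_2$ exists, and is bounded otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from (P4) and Theorem~\ref{t:hhs}. For (2), only the extra edges need attention. By (P5), an edge associated to $D$ either changes $\pi_Y$ by a uniformly bounded amount, or has $Y\subseteq D$ and lies uniformly close to $Q_Y$.

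If $Y\notin\HH$, then no member of $\HH$ is contained in $Y$. So the members not cut by $\partial Y$ are exactly those contained in $A(Y)$. If $A\in\HH$, then no member is orthogonal to $A$. So the members not cut by $\partial A$ are exactly those contained in $A$. Parts (3) and (4) now follow from (1) and (P1), together with the fact that $\pi_A(Q_A)$ is unbounded.

For (5), every member of $\HH$ that is not contained in both $A_i$ is cut by $\partial A_1$ or by $\partial A_2$. If $A_1\wedge A_2$ does not exist, the intersection is therefore bounded. If it does exist, its boundary is disjoint from both $\partial A_i$. Then (1) places the intersection near $Q_{A_1\wedge A_2}$, and (4) gives the reverse inclusion.
\end{proof}

By Theorem~\ref{t:hhs}(3), the map $\M(\HH)\to\C(\Sigma)$ is alignment preserving. By Dowdall--Taylor \cite[Theorem 3.2]{DT}, it induces a homeomorphism onto $\EL$ from the set of endpoints of those quasigeodesic rays that are unbounded in $\C(\Sigma)$. We use this to regard $\EL$ as a subspace of $\partial\M(\HH)$.

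\subsection{Thin sets}

The next definition is a variant of Gromov's macroscopic dimension.

\begin{definition}[Thin space]
A metric space $P$ is \textbf{thin} if for all $k$ and $r$ there is an $R$ with the following property. Let $\Delta$ be a finite simplicial complex of dimension at most $k$. Let $u$ map its vertices to $P$, sending adjacent vertices to points at distance at most $r$. Then there is a continuous map $p$ from $\Delta$ to a polyhedron of dimension at most $\xi-3$, such that $d(u(v),u(v'))\leq R$ whenever $v$ and $v'$ are vertices of closed simplices whose images under $p$ meet.
\end{definition}

Bounded spaces are thin. Since the definition involves only finite subsets, we also have the following.

\begin{lemma}\label{l:hered}
Suppose that every finite subset of $P$ embeds quasi-isometrically, with fixed constants, into a member of a fixed finite list of thin spaces. Then $P$ is thin.\qed
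\end{lemma}

The next estimate resembles the bound of Bestvina--Bromberg \cite{BB} on the asymptotic dimension of the curve graph, but it is much softer.

\begin{lemma}\label{l:thin}
Let $\HH$ have rank one, and let $A\in\HH\setminus\{\Sigma\}$ have genus $g'$ and a total of $b'$ punctures and boundary components. If $4g'+b'\leq\xi$, then $Q_A$ is thin in $\M(\HH)$.
\end{lemma}

\begin{proof}
Regard the boundary components of $A$ as punctures. The puncture-fixing mapping class group of $A$ acts properly and cocompactly on Harer's spine $E$, which is a contractible complex of dimension at most $4g'+b'-3\leq\xi-3$ \cite{Har}. Points of $E$ have coarsely defined projections to the non-annular domains in $A$. Define the \emph{size} of a subset of $E$ to be the supremum of the diameters of its projections to the $U\in\HH$ with $U\subseteq A$.

We claim that a map $S^j\to E$ whose image has size at most $s$ extends to a map of the ball whose image has size bounded in terms of $s$ and $j$. By Durham--Minsky--Sisto \cite{DMS}, mapping class groups admit a bicombing by uniform hierarchy paths, in which paths with nearby endpoints fellow travel synchronously. Triangulate $S^j$ so finely that the simplices have images of diameter at most one. Join the image of each vertex to a fixed point of the image by a combing path. Since $E$ is uniformly contractible, we can fill in the cone on $S^j$ cell by cell, staying within bounded distance of these paths. Each path projects close to a geodesic in each $\C(U)$, and the claim follows.

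Now let $\Delta$ and $u\colon\Delta^{(0)}\to Q_A$ be as in the definition. Send each vertex $v$ to a point of $E$ with coarsely the same projections as $u(v)$. Using the claim, extend over the skeleta to a map $p\colon\Delta\to E$ under which each simplex has size bounded in terms of $k$ and $r$. If $v$ and $v'$ lie in simplices whose images meet, then $d_U(u(v),u(v'))$ is bounded for all $U\in\HH$ contained in $A$. It is bounded for the other $U\in\HH$ by (P4). Theorem~\ref{t:hhs}(1) finishes the proof.
\end{proof}

\section{Thin sets do not separate}\label{s:sep}

The goal of this section is Lemma~\ref{l:nonsep}. The idea is that any two open sets in $\EL$ are joined by a cube whose dimension is too large for a thin set to cut it.

\subsection{Cubes of ending laminations}

\begin{lemma}\label{l:miss}
Let $\lambda\in\EL$. Every continuous map $v\colon I^{\xi-2}\to\EL$ is a uniform limit of continuous maps that miss $\lambda$.
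\end{lemma}

\begin{proof}
Choose $h_j\colon I^{\xi-2}\to\PML$ with $\delta(v(s),h_j(s))<1/j$, by Theorem~\ref{t:gabai}(2). Since $(\xi-2)+(\xi-1)<2\xi-1$, there is a generic PL map $h_j'$ within $1/j$ of $h_j$ that misses the cell of measures on $\lambda$. By \eqref{e:tangent} and compactness, $\inf_s\delta(\lambda,h'_j(s))$ is positive. Choose $\epsilon_j>0$ smaller than this infimum and than $1/j$. Then choose $v_j\colon I^{\xi-2}\to\EL$ with $\delta(v_j(s),h_j'(s))<\epsilon_j$ for all $s$. The map $v_j$ misses $\lambda$.

Suppose that $s_j\to s$. By \eqref{e:tangent} we have $h_j(s_j)\to v(s)$. The sequence $h'_j(s_j)$ has the same accumulation points in $\PML$, so $h_j'(s_j)\to v(s)$. By \eqref{e:tangent} again, $v_j(s_j)\to v(s)$. Hence $v_j\to v$ uniformly.
\end{proof}

\begin{lemma}\label{l:light}
Light maps are dense in the space of continuous maps $I^{\xi-1}\to\EL$.
\end{lemma}

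\begin{proof}
Fix a coordinate direction and rational numbers $0\leq\alpha<\beta\leq1$. Let $H_s$ be the slice of the cube on which the chosen coordinate equals $s$. Consider the maps $u$ with
\[\bigcap_{s\in[\alpha,\beta]}u(H_s)=\varnothing.\]
This condition is witnessed by finitely many slices, so it is open.

It is also dense. Given $u$, let $v$ be its restriction to $H_\alpha$. By Lemma~\ref{l:miss} and compactness, there are maps $v_1,\ldots,v_n$ as close to $v$ as we like, such that no point of the image of $v$ lies in all of their images. As $\EL$ is locally $(\xi-2)$--connected, each $v_i$ is joined to $v$ by a small homotopy. Reparametrize $u$ slightly so that it equals $v$ on every slice of a narrow slab next to $H_\alpha$. In that slab, insert each of these homotopies followed by its reverse. The resulting map is close to $u$ and satisfies the condition.

By the Baire category theorem, a dense set of maps satisfies all of these countably many conditions. Such maps are light, because a nondegenerate continuum meets all the slices over some rational interval in some direction.
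\end{proof}

\subsection{Thin pairs}

Let $\HH$ have rank one. Fix a $t$--invariant bi-infinite path through $1$ in the Cayley graph, and let $\ell_x$ be its translate by $x$. These lines are uniform quasigeodesics in $\C(\Sigma)$, hence in $\M(\HH)$, and their endpoints lie in $\EL$.

By hyperbolicity there is a uniform $\kappa$ with the following property. Let $P\subseteq G$, and suppose that each of the two halves of $\ell_x$ issuing from $x$ either meets $P$ or ends in the limit set of $P$. Then $x$ is within $\kappa$ of a geodesic with endpoints in $P$.

\begin{definition}[Thin pair]
A \textbf{thin pair} in $\M(\HH)$ consists of subsets $P\subseteq P^+\subseteq G$, such that $P^+$ is thin and contains every vertex within $\kappa$ of a geodesic with endpoints in $P$.
\end{definition}

\begin{lemma}\label{l:dim}
Let $(P,P^+)$ be a thin pair, and let $\Lambda\subseteq\partial\M(\HH)$ be the limit set of $P$. Then every compact subset $J\subseteq\Lambda\cap\EL$ has dimension at most $\xi-3$.
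\end{lemma}

\begin{proof}
We may assume that $P$ is nonempty. Base Gromov products at a point $o\in P$, and fix a large integer $n$. For $\lambda\in J$, choose a point of $P$ whose Gromov product with $\lambda$ is much larger than $n$. Let $z(\lambda)\in P^+$ be the vertex at distance $n$ from $o$ on a geodesic from $o$ to that point. There is an $r$, depending only on the hyperbolicity constant, such that
\[(\lambda|\lambda')\geq n\ \Longrightarrow\ d_\HH(z(\lambda),z(\lambda'))\leq r,\qquad (\lambda|\lambda')\geq n-d_\HH(z(\lambda),z(\lambda'))-r.\]

Take a finite open cover of $J$ whose nerve $\Delta$ has dimension at most $\dim\EL$, and which is so fine that points in intersecting members have Gromov product at least $n$. Send each member of the cover to $z(\lambda)$, for some $\lambda$ in that member. Thinness of $P^+$ gives a map $p$ on $\Delta$ and a constant $R$ that does not depend on $n$. Compose $p$ with a partition of unity map $J\to\Delta$. If $\lambda$ and $\lambda'$ have the same image, then $d_\HH(z(\lambda),z(\lambda'))\leq R+2r$, and so $(\lambda|\lambda')\geq n-R-3r$. Letting $n\to\infty$, we conclude by (D1).
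\end{proof}

\begin{lemma}[Non-separation Lemma]\label{l:nonsep}
Let $\HH$ have rank one.
\begin{enumerate}
\item If $(P,P^+)$ is a thin pair, then any two vertices outside $P^+$ are joined by a path in $\M(\HH)$ that avoids $P$.
\item If $(P_1,P_1^+)$ and $(P_2,P_2^+)$ are thin pairs, then $P_1\cup P_2\neq G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda$ be the limit set of $P$, which is closed. Suppose that $\lambda\notin\Lambda$ is a boundary point. A geodesic between vertices close to $\lambda$ stays close to $\lambda$, so all vertices close enough to $\lambda$ lie in one component $c(\lambda)$ of $\M(\HH)\setminus P$. The function $c$ is locally constant on the complement of $\Lambda$.

We claim that $c$ is constant on $\EL\setminus\Lambda$. Let $\lambda,\lambda'$ be two points of this set. Since $\EL$ is path connected, Lemma~\ref{l:light} gives a light map $u\colon I^{\xi-1}\to\EL$ that passes as close as we like to both. By Lemma~\ref{l:dim} and (D2), the set $u^{-1}(\Lambda)$ has dimension at most $\xi-3$. Its complement is connected by (D3), and so $c(\lambda)=c(\lambda')$.

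If $x\notin P^+$, then by the choice of $\kappa$, one half of $\ell_x$ avoids $P$ and ends in $\EL\setminus\Lambda$. This proves (1).

If $P_1\cup P_2=G$, then the two limit sets cover $\EL$. Their preimages under a light map would be closed sets of dimension at most $\xi-3$ covering $I^{\xi-1}$, contrary to (D3).
\end{proof}

\section{Lifting quasi-isometries}\label{s:lift}

In this section we show that a quasi-isometry between hyperbolic models controls the projections to all domains with thin regions.

\begin{definition}[The family $\HH^+$]
For $\HH$ of rank one, let $\HH^+$ consist of $\HH$ together with all $Y\notin\HH$ for which $Q_Y$ is thin in $\M(\HH)$.
\end{definition}

If $Y\subseteq Y'$ and $Y'\notin\HH$, then $Q_{Y'}$ lies in a bounded neighborhood of $Q_Y$, by (P5). Hence $\HH^+$ is a witness family.

\begin{theorem}[Lifting Theorem]\label{t:lift}
Let $\HH$ and $\KK$ have rank one, and let $\phi\colon\M(\HH)\to\M(\KK)$ be a quasi-isometry.
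\begin{enumerate}
\item There is a quasi-isometry $\tilde\phi\colon\M(\HH^+)\to\M(\KK^+)$ such that $d_\KK(\phi(x),\tilde\phi(x))$ is bounded.
\item There is a constant $C$ such that for every $D\in\HH^+\setminus\HH$, the set $\phi(Q_D)$ lies in the $C$--neighborhood in $\M(\KK)$ of $Q_Y$, for some $Y\in\KK^+\setminus\KK$.
\end{enumerate}
\end{theorem}

\subsection{Projections far from a thin region}

For $Y\in\KK^+\setminus\KK$, write
\[\beta_Y(x)=d_\KK(\phi(x),Q_Y).\]

\begin{lemma}\label{l:generic}
For every $K$, there exist a constant $\rho$, an increasing function $\omega$, a finite set $F\subseteq G$, and finite sets $F_D\subseteq Q_D$ for $D\in\RR\setminus\HH^+$, with the following properties. Let $\phi\colon\M(\HH)\to\M(\KK)$ be a $K$--quasi-isometry, let $Y,Y'\in\KK^+\setminus\KK$, and let $x,y\in G$.
\begin{enumerate}
\item If $\beta_Y(x)>\rho$ and $d_\HH(x,y)\leq1$, then $d_Y(\phi(x),\phi(y))\leq\rho$.
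\item If $\beta_Y(x),\beta_Y(y)>\rho$, then $d_Y(\phi(x),\phi(y))\leq\omega(|x^{-1}y|)$.
\item Some $z\in xF$ has $\beta_Y(z),\beta_{Y'}(z)>\rho$.
\item For each $D\in\RR\setminus\HH^+$, some $z\in xF_D$ has $\beta_Y(z)>\rho+2K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $r=(2K+1)r_0+2K$. By Lemma~\ref{l:regions}(2), part (1) holds with $r$ in place of $\rho$. By quasiconvexity of $Q_Y$ and the Morse lemma, for every $s$ there is an $s^+\geq s$, depending only on $s$ and $K$, such that $\beta_Y\leq s^+$ within distance $\kappa$ of any geodesic whose endpoints satisfy $\beta_Y\leq s$. Put $\rho=r^+$.

We prove the other parts by taking limits. Since we can precompose $\phi$ with a left translation, we may assume that $x=1$. Consider any sequence of pairs $(\phi_k,Y_k)$ as in the statement, with associated functions $\beta_k$. As $G$ is countable, we may pass to a subsequence along which the sets $\{\beta_k\leq s\}$ converge pointwise to a set $P_s$, for every $s$. Each finite subset of $P_s$ embeds quasi-isometrically in some $Q_{Y_k}$, with constants depending only on $s$ and $K$. There are finitely many regions up to isometry, so $P_s$ is thin by Lemma~\ref{l:hered}. Thus $(P_s,P_{s^+})$ is a thin pair.

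If (2) fails, then there are a fixed $y$ and a sequence with $\beta_k(1),\beta_k(y)>\rho$ and $d_{Y_k}(\phi_k(1),\phi_k(y))\to\infty$. The Non-separation Lemma gives a path from $1$ to $y$ that avoids $P_r$. For large $k$ we have $\beta_k>r$ along this path. So $d_{Y_k}(\phi_k(1),\phi_k(y))$ is at most $r$ times its length, a contradiction.

If no finite set satisfies (3), then exhausting $G$ by finite sets yields two limit sets of the form $P_\rho$ that cover $G$. This contradicts Lemma~\ref{l:nonsep}(2). If no finite subset of $Q_D$ satisfies (4), then $Q_D$ lies in a limit set $P_{\rho+2K}$. It is then thin, although $D\notin\HH^+$.
\end{proof}

\subsection{Construction of the lift}

\begin{proof}[Proof of Theorem~\ref{t:lift}]
Let $\chi$ be a quasi-inverse of $\phi$, and let $K$ serve for both maps. All bounds below depend only on $K$ and $\Sigma$.

Fix $x\in G$. For $U\in\KK$, let $c_U=\pi_U(\phi(x))$. For $Y\in\KK^+\setminus\KK$, let $c_Y=\pi_Y(\phi(z))$ for some $z\in xF$ with $\beta_Y(z)>\rho$. By Lemma~\ref{l:generic}(2) and (3), any two of these coordinates are close to the projections of a single $\phi(z)$ with $z\in xF$. Theorem~\ref{t:hhs}(2) gives an element $\tilde\phi(x)$ that coarsely realizes them all. It is at bounded $d_\KK$--distance from $\phi(x)$. After enlarging $\omega$, we have for all $Y\in\KK^+\setminus\KK$ and all $x,z\in G$:
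\begin{equation}\label{e:star}
\beta_Y(z)>\rho\quad\Longrightarrow\quad d_Y(\tilde\phi(x),\phi(z))\leq\omega(|x^{-1}z|).
\end{equation}

Suppose now that $D\notin\HH$, that $x,z\in Q_D$, and that $h\in G[D]$. Then $d_\HH(z,hz)\leq1$ and $(hx)^{-1}(hz)=x^{-1}z$. Applying \eqref{e:star} twice, along with Lemma~\ref{l:generic}(1), we get
\begin{equation}\label{e:dagger}
\beta_Y(z)>\rho+2K\quad\Longrightarrow\quad d_Y(\tilde\phi(x),\tilde\phi(hx))\leq2\omega(|x^{-1}z|)+\rho.
\end{equation}

\smallskip\noindent\textbf{The lift is coarsely Lipschitz.} By Theorem~\ref{t:hhs}(1), it suffices to bound $d_Y(\tilde\phi(x),\tilde\phi(y))$ for $Y\in\KK^+$ and for $x,y$ adjacent in $\M(\HH^+)$. These vertices are also adjacent in $\M(\HH)$, which settles the case $Y\in\KK$. Let $Y\notin\KK$. For an edge of the Cayley graph, use \eqref{e:star} and Lemma~\ref{l:generic}(3). For an extra edge, use \eqref{e:dagger} and Lemma~\ref{l:generic}(4).

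\smallskip\noindent\textbf{The lift is a quasi-isometry.} Construct $\tilde\chi$ in the same way. By symmetry, it suffices to bound $d_Y(x,\tilde\chi\tilde\phi(x))$ for $Y\in\HH^+$. This is clear for $Y\in\HH$, so let $Y\notin\HH$. The region $Q_Y$ has uniformly bounded image in $\C(\Sigma)$. So, for a suitable fixed $j$, one of the points $z\in\{x,xt^j\}$ is as far from $Q_Y$ in $\M(\HH)$ as we please. The point $\chi\tilde\phi(z)$ is at bounded $d_\HH$--distance from $z$, so it is also far from $Q_Y$. Lemma~\ref{l:regions}(2) then bounds $d_Y(z,\chi\tilde\phi(z))$, and \eqref{e:star} for $\chi$ bounds $d_Y(\chi\tilde\phi(z),\tilde\chi\tilde\phi(z))$. Since $\tilde\chi\tilde\phi$ is coarsely Lipschitz on $\M(\HH^+)$, the resulting bound at $z$ gives one at $x$. This proves (1).

\smallskip\noindent\textbf{Images of thin regions.} Let $D\in\HH^+\setminus\HH$. Choose $x\in Q_D$, and choose $h\in G[D]$ loxodromic on $\C(D)$. The sequence $h^kx$ goes to infinity in $\M(\HH^+)$ and is bounded in $\M(\HH)$. By (1), there are $Y_k\in\KK^+\setminus\KK$ with
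\[d_{Y_k}(\tilde\phi(x),\tilde\phi(h^kx))\to\infty.\]
By \eqref{e:dagger}, each $z\in Q_D$ satisfies $\beta_{Y_k}(z)\leq\rho+2K$ for all large $k$.

By Lemma~\ref{l:regions}(1), there is a $C_1$ such that $d_U(\phi(z),\partial Y)\leq C_1$ whenever $\beta_Y(z)\leq\rho+2K$ and $\partial Y$ cuts $U\in\KK$. Call $U\in\KK$ \emph{active} if $\pi_U(\phi(Q_D))$ has diameter greater than $2C_1$. Each active domain is cut by $\partial Y_k$ for only finitely many $k$. Finitely many active domains fill the same subsurface as all of them do. So for large $k$, the multicurve $\partial Y_k$ cuts no active domain.

Fix such a $k$ with $\beta_{Y_k}(x)\leq\rho+2K$. If $\partial Y_k$ cuts $U\in\KK$, then $\pi_U(\phi(Q_D))$ lies within $3C_1$ of $\pi_U(\partial Y_k)$. Lemma~\ref{l:regions}(1) now gives (2), with $Y=Y_k$.
\end{proof}

\section{A poset of witnesses}\label{s:poset}

Theorem~\ref{t:lift}(2) says nothing when the thin regions are bounded. In this section we pass to models in which many of them are unbounded, and we extract a combinatorial invariant from these models.

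\subsection{Changing the witness family}

If $\W$ has rank $\nu\geq2$, let $\W^-$ be obtained from $\W$ by deleting every domain that belongs to a pairwise orthogonal subset of size $\nu$. Suppose that $U$ belongs to such a subset, and that $U'\subseteq U$ lies in $\W$. If $U'$ is a boundary annulus of $U$, then it belongs to the same subset by maximality. Otherwise it can take the place of $U$. Hence $\W^-$ is a witness family, and its rank is less than $\nu$.

\begin{theorem}[Behrstock--Hagen--Sisto {\cite[Theorem 6.2 and Corollary 6.3]{BHS21}}]\label{t:descent}
Let $\phi\colon\M(\W)\to\M(\W')$ be a quasi-isometry. Then $\W$ and $\W'$ have the same rank $\nu$. If $\nu\geq2$, then $\phi$ is also a quasi-isometry $\M(\W^-)\to\M(\W'^-)$.
\end{theorem}

Let us recall why their results apply. They show that $\nu$ is the largest dimension of a quasiflat, and that a $\nu$--dimensional quasiflat has diameter in $\M(\W'^-)$ bounded in terms of its constants. It remains to see that the endpoints of each new edge of $\M(\W^-)$ lie near a uniform $\nu$--dimensional quasiflat of $\M(\W)$. They lie near a standard product region with $\nu$ factors of rank one. Each factor is hyperbolic and cobounded, and it contains the axis of a pseudo-Anosov map or of a twist. So any two of its points lie near a uniform bi-infinite quasigeodesic, and the product of these lines is the required quasiflat.

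We now fix subsurfaces $L\subset T\subset\Sigma$, each with one boundary component. The subsurface $T$ has genus $\lfloor g/3\rfloor$ and $\lfloor b/3\rfloor$ punctures. The difference $T\setminus L$ has genus one if $g\geq3$ and genus zero otherwise. It has one puncture if $b\geq3$ and none otherwise. Set
\[B_0=\Sigma\setminus T.\]
There are three pairwise disjoint translates $T=T_1,T_2,T_3$ of $T$ with distinct boundary curves. If $L$ has genus $l$ and $q$ punctures, then
\[4l+q\geq\frac{4(g-5)+(b-5)}{3}\geq g+4,\]
because $g+b\geq37$. Equivalently, $4(g-l)+(b-q+1)\leq\xi$. Lemmas~\ref{l:regions}(3) and~\ref{l:thin} therefore give
\begin{equation}\label{e:L}
L\in\HH^+\quad\text{for every witness family $\HH$ of rank one.}
\end{equation}

\begin{proposition}\label{p:reduce}
Let $\phi\colon\M(\W)\to\M(\W')$ be a quasi-isometry. Then there are families $\HH,\KK$ of rank one with $B_0\in\HH$, and a quasi-isometry $\psi\colon\M(\HH)\to\M(\KK)$, such that $d_\Sigma(\phi(x),\psi(x))$ is bounded.
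\end{proposition}

\begin{proof}
Apply Theorem~\ref{t:descent} until the rank is one. Then apply the Lifting Theorem once. By \eqref{e:L}, the family on the source now contains a translate of $L$ inside $T_2$, and so it contains $B_0$. Finally, apply Theorem~\ref{t:descent} again until the rank is one.

We must check that $B_0$ is never deleted. Suppose that it belongs to a pairwise orthogonal set of largest size $\nu\geq2$. The other members lie in $T$; let $U$ be one of them. Replacing $B_0$ by translates of $U$ in $T_2$ and $T_3$ gives a pairwise orthogonal set of size $\nu+1$, which is impossible.
\end{proof}

\subsection{The poset $\Omega$}

From now until the end of Section~\ref{s:acl}, fix $\psi\colon\M(\HH)\to\M(\KK)$ as in Proposition~\ref{p:reduce}.

\begin{definition}[The poset $\Omega$]
Let $\Omega_0$ be the set of maximal elements among the domains $A(Y)$, for $Y\in\HH^+\setminus\HH$. Let $\Omega$ be the set of all domains $A_1\wedge A_2$ with $A_1,A_2\in\Omega_0$, ordered by inclusion. Define $\Omega_0'$ and $\Omega'$ from $\KK$ in the same way.
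\end{definition}

The group $G$ acts on $\Omega$, and $\Omega_0$ is the set of maximal elements of $\Omega$.

\begin{lemma}\label{l:theta}
There is an order isomorphism $\theta\colon\Omega\to\Omega'$ such that the Hausdorff distance between $\psi(Q_A)$ and $Q_{\theta(A)}$ is bounded independently of $A\in\Omega_0$.
\end{lemma}

\begin{proof}
Let $A\in\Omega_0$. Since $Q_A$ is unbounded, Theorem~\ref{t:lift}(2) and Lemma~\ref{l:regions} place $\psi(Q_A)$ in a bounded neighborhood of $Q_{A'}$, for some $A'\in\Omega'_0$. In the same way, a quasi-inverse of $\psi$ takes $Q_{A'}$ into a bounded neighborhood of $Q_{A''}$, for some $A''\in\Omega_0$. These bounds do not depend on $A$, as there are finitely many orbits of nested pairs of domains. Lemma~\ref{l:regions}(4) gives $A\subseteq A''$, so $A=A''$. Thus $\psi(Q_A)$ and $Q_{A'}$ are at bounded Hausdorff distance, and $\theta(A)=A'$ defines a bijection $\Omega_0\to\Omega'_0$.

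By Lemma~\ref{l:regions}(5), the domain $A_1\wedge A_2$ exists if and only if $\theta(A_1)\wedge\theta(A_2)$ does, and then $\psi$ matches their regions up to finite Hausdorff distance. By Lemma~\ref{l:regions}(4), this extends $\theta$ to a well-defined order isomorphism.
\end{proof}

\subsection{Connectivity and definability}

The domain $L$ is orthogonal to $B_0$, so $L\in\HH^+\setminus\HH$ and $A(L)=\Sigma\setminus L$. Choose $a\in\Omega_0$ containing $\Sigma\setminus L$, and let $\OO=G\cdot a$. The curves of $\partial a$ are nonperipheral in $T$. The complement of $a$ is connected, because $a$ is a complementary component of a connected subsurface.

Let $\Gamma$ be the graph on $\Omega$ in which distinct comparable elements are adjacent. We say that $B\in\Omega$ \textbf{crosses} a curve $\gamma$ if $i(\partial B,\gamma)>0$. Let $\Gamma_\gamma$ be the subgraph spanned by the elements that cross $\gamma$.

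\begin{lemma}\label{l:orbit}
If $h,h'\in G[T]$ and the multicurves $h\partial a$ and $h'\partial a$ fill $T$, then $ha\wedge h'a=B_0$. In particular, $B_0\in\Omega$. Moreover, $\OO$ lies in a single component of $\Gamma$.
\end{lemma}

\begin{proof}
Both $ha$ and $h'a$ contain $B_0$. A non-annular domain contained in both is cut by neither boundary, and so it is disjoint from $T$. This proves the first claim.

The component of $\Gamma$ containing $a$ and $B_0$ is preserved by the stabilizer of $B_0$, which contains $G[T]$ and an orientation-reversing element. It is also preserved by $G[\Sigma\setminus L]$, which fixes $a$. So it suffices to see that $G[T]$ and $G[\Sigma\setminus L]$ generate $\Mod(\Sigma)$.

By the Birman exact sequence \cite{FM}, $\Mod(\Sigma)$ is generated by lifts of the Lickorish twists, the half twists along a chain of arcs through the punctures, and the pushes of one puncture along standard loops around the handles. List the handles and punctures of $L$ first, and those of $T\setminus L$ next. Then each twist and half twist can be taken in $T$ or in $\Sigma\setminus L$. If $b\geq3$, the same holds for the pushes of the puncture in $T\setminus L$. If $b\in\{1,2\}$, then $T\setminus L$ contains a handle, and each loop around a handle of $L$ is the image under $G[T]$ of a loop in $\Sigma\setminus L$ around that handle.
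\end{proof}

\begin{lemma}\label{l:connected}
For every curve $\gamma$, the elements of $\OO$ that cross $\gamma$ lie in a single component of $\Gamma_\gamma$.
\end{lemma}

\begin{proof}
We first treat elements far from $\gamma$. Bounded sets are thin, so we can apply Lemma~\ref{l:nonsep}(1) to a ball in $\M(\{\Sigma\})$. Each extra edge of the resulting path can be replaced by a path of the Cayley graph inside a region. Hence for every $r$ there is an $r'$ such that any two elements $x$ with $d_\Sigma(x,\gamma)\geq r'$ are joined by a path in the Cayley graph on which $d_\Sigma(\cdot,\gamma)\geq r$.

For each generator $s$, fix a path in $\Gamma$ from $a$ to $sa$. Concatenating translates of these paths turns the path above into a path in $\Gamma$. If $r$ is large, this path lies in $\Gamma_\gamma$. So all the elements $xa$ with $d_\Sigma(x,\gamma)\geq r'$ lie in one component of $\Gamma_\gamma$.

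Now take any element of $\OO$ that crosses $\gamma$. After a translation, we may assume that it is $a$. Choose a path in $\Gamma$ from $a$ to some $xa$, where $d_\Sigma(x,\partial a)$ is much larger than $r'+d_\Sigma(\gamma,\partial a)$. Let $u$ be the product of a pseudo-Anosov map on $a$ and, if $\Sigma\setminus a$ is a non-annular domain, a pseudo-Anosov map on $\Sigma\setminus a$.

We claim that every $B\in\Omega$ crosses $u^{-k}\gamma$ for all large $k$. The curve $\gamma$ cuts each domain on which $u$ is pseudo-Anosov. So if $\partial B$ cuts one of these domains, the claim follows from (P1). Otherwise $\partial B\subseteq\partial a$. Since $B$ is not orthogonal to $a$, this forces $a\subseteq B$, and then $B=a$ by maximality. The claim holds in this case as well.

For large $k$, the image of our path under $u^k$ therefore lies in $\Gamma_\gamma$. It joins $a$ to $u^kxa$. As $u$ fixes $\partial a$, we have $d_\Sigma(u^kx,\gamma)\geq r'$.
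\end{proof}

\begin{lemma}\label{l:definable}
For every curve $\gamma$, the element $a$ is definable in $\Omega$ over four elements of $\OO$ that cross $\gamma$.
\end{lemma}

\begin{proof}
The curve $\partial T$ is nonperipheral in $a$. Choose $u_1,u_2\in G[a]$ such that $u_1\partial T$ and $u_2\partial T$ are far apart in $\C(a)$, and are far from $\pi_a(\gamma)$ if $\gamma$ cuts $a$. Any domain containing both $u_1B_0$ and $u_2B_0$ contains $a$. So $a$ is the only element of $\Omega$ above both.

The curve $\gamma$ cuts each $u_iT$. Indeed, if $\gamma$ cuts $a$, then it crosses $u_i\partial T$. If not, then it is fixed by $u_i$ and can be isotoped into $L$, so it is nonperipheral in $T$. Choose $h_i,h_i'\in G[u_iT]$ such that $h_i\partial a$, $h_i'\partial a$ and $\gamma$ have projections that are pairwise far apart in $\C(u_iT)$. Then $h_ia$ and $h'_ia$ cross $\gamma$. Since $u_i$ fixes $a$, Lemma~\ref{l:orbit} gives $h_ia\wedge h'_ia=u_iB_0$, which is their greatest lower bound in $\Omega$. The lemma follows.
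\end{proof}

\section{Algebraic closure and subsurface projections}\label{s:acl}

The goal of this section is Proposition~\ref{p:proj}, which says that $\theta$ cannot create large subsurface projections.

\subsection{Partial twists of an ultrapower}

Let $Y=(Y_k)$ be a sequence of domains. We say that $B=(B_k)\in\Omega^*$ \textbf{cuts} $Y$ if $\partial B_k$ cuts $Y_k$ for almost all $k$. Two elements $B,B'$ that cut $Y$ are equivalent if $d_{Y_k}(\partial B_k,\partial B'_k)$ is bounded on some set in the ultrafilter. We call the equivalence classes \textbf{$Y$--galaxies}. These definitions and the next lemma apply equally to $\Omega'$.

\begin{lemma}[Partial Twist Lemma]\label{l:twist}
Let $\TT$ be a $Y$--galaxy.
\begin{enumerate}
\item An element outside $\TT$ that is comparable to an element of $\TT$ does not cut $Y$.
\item No element of $\TT$ is algebraic over $\Omega^*\setminus\TT$.
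\end{enumerate}
\end{lemma}

\begin{proof}
Comparable domains have disjoint boundaries, so (1) follows from (P1).

Let $B\in\TT$. By (P6), there are loxodromic elements $h_k\in G[Y_k]$ that move $\pi_{Y_k}(\partial B_k)$ a uniformly bounded distance. The automorphism $h=(h_k)$ of $\Omega^*$ preserves $\TT$, and the orbit of $B$ under it is infinite. By (1) and (P6), it fixes every element outside $\TT$ that is comparable to an element of $\TT$. So the map that equals $h$ on $\TT$ and the identity elsewhere is also an automorphism. This proves (2).
\end{proof}

\subsection{The algebraic closure of a filling pair}

We call $c_1,c_2\in\OO$ a \textbf{filling pair} if every curve is crossed by at least one of them.

\begin{proposition}\label{p:acl}
If $c_1,c_2$ is a filling pair, then $\OO\subseteq\acl(c_1,c_2)$.
\end{proposition}

\begin{proof}
It suffices to show that $a\in\acl(c_1,c_2)$. By Lemmas~\ref{l:connected} and~\ref{l:definable}, each $\Gamma_\gamma$ has a finite connected subgraph $F_\gamma$ that contains one of the $c_i$, and over which $a$ is definable.

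We first reduce to finitely many of these subgraphs. Give the set of curves the topology generated by the sets $\{\gamma\mid i(\gamma,\alpha)>0\}$, where $\alpha$ is a curve. Every collection of curves that fills $\Sigma$ has a finite subcollection that fills. So this topology is compact, by Alexander's subbase theorem. The condition $F_{\gamma'}\subseteq\Gamma_\gamma$ is open in $\gamma$. Hence there are curves $\gamma_1,\ldots,\gamma_n$ such that every $\Gamma_\gamma$ contains some $F_{\gamma_j}$. Let $F$ consist of $a$, $c_1$, $c_2$ and the vertices of these $n$ subgraphs.

Suppose that $a\notin\acl(c_1,c_2)$. Choose a maximal set $E$ such that $\{c_1,c_2\}\subseteq E\subseteq F$ and $a\notin\acl(E)$. There is an elementary map $\eta\colon F\to\Omega^*$ that fixes $E$ pointwise and has $\eta(a)\notin\Omega$. Write $\eta(a)=(a_k)$. By (P2), there are domains $Y_k$ cut by $\partial a_k$ such that $d_{Y_k}(\partial a_k,1)\to\infty$ along the ultrafilter. By (P2) again, the $Y$--galaxy $\TT$ of $\eta(a)$ contains no element of $\Omega$.

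Let $E'=\{z\in F\mid\eta(z)\notin\TT\}$, so that $E\subseteq E'$. By the Partial Twist Lemma, $\eta(a)\notin\acl(\eta(E'))$. As $\eta$ is elementary, we get $a\notin\acl(E')$. Therefore $E'=E$.

Let $E_0$ be the set of elements of $E$ that are adjacent to an element of $F\setminus E$. Each of them lies outside $\TT$ and is comparable to an element of $\eta(F\setminus E)\subseteq\TT$. So none of them cuts $Y$. Since $E_0$ is finite, there is an index $k$ such that none of their boundaries cuts $Y_k$. Let $\gamma$ be a nonperipheral curve of $Y_k$, or its core if $Y_k$ is an annulus. Then $\Gamma_\gamma$ is disjoint from $E_0$.

Some $F_{\gamma_j}$ lies in $\Gamma_\gamma$. It is connected, it meets $E$, and it avoids $E_0$, so it is contained in $E$. Thus $a$ is definable over $E$, a contradiction.
\end{proof}

\begin{proposition}\label{p:proj}
There is an increasing function $\omega$ such that
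\[d_Y(\partial\theta(xa),\partial\theta(ya))\leq\omega(|x^{-1}y|)\]
for all $x,y\in G$ and every domain $Y$ cut by both multicurves.
\end{proposition}

\begin{proof}
If not, then there are $a_1,a_2\in\OO$, elements $x_k\in G$ and domains $Y_k$ such that
\[d_{Y_k}(\partial\theta(x_ka_1),\partial\theta(x_ka_2))\to\infty.\]
The maps $\theta\circ x_k$ define an isomorphism $\Theta\colon\Omega^*\to\Omega'^*$. The elements $\Theta(a_1)$ and $\Theta(a_2)$ lie in distinct $Y$--galaxies $\TT_1$ and $\TT_2$.

Choose three elements of $\OO$, any two of which form a filling pair. The image of each lies outside $\TT_1$ or outside $\TT_2$. So there is a filling pair $c_1,c_2$ whose images lie outside the same $\TT_i$. By the Partial Twist Lemma, $\Theta(a_i)$ is not algebraic over $\Theta(c_1)$ and $\Theta(c_2)$. This contradicts Proposition~\ref{p:acl}.
\end{proof}

\section{Quasi-isometric rigidity}\label{s:proof}

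We now reduce to the curve graph and prove the results stated in the introduction.

\subsection{Reduction to the curve graph}

\begin{proposition}\label{p:lip}
Every quasi-isometry $\phi\colon\M(\W)\to\M(\W')$ is coarsely Lipschitz as a map from $\M(\{\Sigma\})$ to itself.
\end{proposition}

\begin{proof}
It suffices to prove this for the map $\psi$ of Proposition~\ref{p:reduce}. Choose $s\in G$ such that $a,sa$ is a filling pair, and set
\[m(x)=\partial\theta(xa)\cup\partial\theta(xsa).\]
The point $x$ is at bounded distance from $Q_{xa}$ and $Q_{xsa}$. So Lemma~\ref{l:theta} bounds $d_\Sigma(m(x),\psi(x))$ independently of $x$.

We claim that $m(x)$ cuts every domain $Y$. If not, then $G[Y]$ fixes $\theta(xa)$ and $\theta(xsa)$. By Proposition~\ref{p:acl}, every element of $\theta(\OO)$ then has a finite $G[Y]$--orbit, so its boundary does not cut $Y$. This makes the image of $\psi$ bounded in $\C(\Sigma)$, whereas $\psi$ is coarsely onto. The claim follows, and Proposition~\ref{p:proj} gives
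\begin{equation}\label{e:m}
d_Y(m(x),m(y))\leq\omega(|x^{-1}y|+2|s|)\quad\text{for all $x,y\in G$ and all domains $Y$.}
\end{equation}

Let $D\neq\Sigma$ and let $x,y\in Q_D$. We must bound $d_\Sigma(m(x),m(y))$ independently of $D$, $x$ and $y$. Let $\tau$ be the Dehn twist about a component of $\partial D$. Since $\HH$ contains no annuli, the powers of $\tau$ move each point of $Q_D$ a uniformly bounded distance in $\M(\HH)$. So there is a $C$, depending only on $\psi$, such that
\[d_\Sigma(m(x),m(\tau^kx))\leq C,\qquad d_\Sigma(m(y),m(\tau^ky))\leq C\qquad\text{for all }k.\]

The stabilizer of a filling pair is finite and $\theta$ is injective, so $m(\tau^kx)$ takes infinitely many values. By (P2), we can choose $k$ and $Y$ so that $d_Y(m(x),m(\tau^kx))$ is as large as we like. Since $(\tau^kx)^{-1}(\tau^ky)=x^{-1}y$, inequality \eqref{e:m} shows that $d_Y(m(y),m(\tau^ky))$ is then also large. In particular $Y\neq\Sigma$. By (P3), the multicurve $\partial Y$ lies within $C$ plus a uniform constant of both $m(x)$ and $m(y)$ in $\C(\Sigma)$. This is the required bound.
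\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems~\ref{t:body} and~\ref{t:main}]
Apply Proposition~\ref{p:lip} to $\phi$ and to a quasi-inverse. It follows that $\phi$ induces a quasi-isometry of $\C(\Sigma)$. By Theorem~\ref{t:RS}, there is a unique $f\in G$ such that $d_\Sigma(\phi(x),fx)$ is bounded. Composing $\phi$ with $f^{-1}$, we may assume that $f=1$.

Fix a large $j$, and let $x\in G$ and $U\in\W'\setminus\{\Sigma\}$. For one of the points $z\in\{x,xt^j\}$, the multicurve $\partial U$ is so far from $z$ in $\C(\Sigma)$ that (P3) bounds $d_U(z,\phi(z))$. The distances $d_U(x,z)$ and $d_U(\phi(x),\phi(z))$ are bounded in terms of $j$ and $K$. So $d_U(x,\phi(x))$ is bounded independently of $x$ and $U$. By Theorem~\ref{t:hhs}(1), the map $\phi$ is at bounded $d_{\W'}$--distance from the identity.

The identity is therefore a quasi-isometry $\M(\W)\to\M(\W')$. A domain $U$ lies in $\W$ if and only if $G[U]$ has unbounded orbits in $\M(\W)$. Hence $\W=\W'$.

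It remains to control the bound. The lines $x\langle t\rangle$ have uniformly bounded projections to all proper domains, so they are uniformly Morse in $\M(\W)$ \cite{ABD}. The quasigeodesic $\phi(x\langle t\rangle)$ is at finite Hausdorff distance from $x\langle t\rangle$, and hence at a distance bounded in terms of $K$. The same holds for a pseudo-Anosov element $t'$ independent of $t$. So $\phi(x)$ is close to both $x\langle t\rangle$ and $x\langle t'\rangle$. These lines diverge in $\C(\Sigma)$, and so $d_\W(x,\phi(x))$ is bounded in terms of $K$.

This proves Theorem~\ref{t:body}, and Theorem~\ref{t:main} follows by Lemma~\ref{l:model}.
\end{proof}

Corollary~\ref{c:group} is the case $X=X'$ of Theorem~\ref{t:main}.

\begin{proof}[Proof of Corollary~\ref{c:class}]
Lemma~\ref{l:model} gives one direction. Conversely, suppose that $X$ and $X'$ are quasi-isometric. Then $\Mod^\pm(\Sigma)\cong\Mod^\pm(\Sigma')$ by Corollary~\ref{c:group}. For surfaces of complexity at least four, this implies that $\Sigma$ and $\Sigma'$ are homeomorphic \cite{Sha}. Now apply Theorem~\ref{t:main}.
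\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:multi}]
Let $Y$ be a non-annular domain whose pants decompositions have $n$ curves. The largest multicurves that miss $Y$ have $\xi-n$ components. So $Y$ is a witness for the $k$--multicurve graph exactly when $n>\xi-k$. Every value $1\leq n\leq\xi$ occurs, and hence different values of $k$ give different witnesses.
\end{proof}

\end{document}
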